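\documentclass[11pt,reqno]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsfonts,amsthm,amsmath,amssymb}
\usepackage{enumerate}

\newcommand{\Zz}{\mathbb{Z}}
\newcommand{\Rr}{\mathbb{R}}
\newcommand{\Qq}{\mathbb{Q}}
\newcommand{\Ff}{\mathbb{F}}
\newcommand{\bx}{\mathbf{x}}
\newcommand{\br}{\mathbf{r}}
\newcommand{\bc}{\mathbf{c}}
\newcommand{\bk}{\mathbf{k}}
\newcommand{\bv}{\mathbf{v}}
\newcommand{\bF}{\mathbf{F}}
\newcommand{\fc}{\mathfrak{c}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}

\title[The triple correlation of $\alpha n^2$]{The triple correlation of $\alpha n^2$ modulo one for almost all $\alpha$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that, for almost every real number $\alpha$, the sequence $\alpha n^2$ modulo one has Poissonian triple correlation at the scale of the mean spacing.
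\end{abstract}

\maketitle

\section{Introduction}

A theorem of Rudnick and Sarnak \cite{RS} asserts that for almost every real $\alpha$ and every bounded interval $I$,
\begin{equation}\label{pair}
\lim_{N\to\infty}\frac1N\#\left\{1\leq x\neq y\leq N:\ \alpha(x^2-y^2)\in N^{-1}I+\Zz\right\}=|I|.
\end{equation}
Thus, at the scale of their mean spacing, the points $\alpha n^2$ modulo one form as many close pairs as independent uniform random points do. Heath-Brown \cite{HB10} gave another proof, and a recent preprint of Hille \cite{Hille} obtains \eqref{pair} for every irrational $\alpha$ of irrationality exponent less than three.

In accordance with the predictions of Berry and Tabor \cite{BT}, all the local statistics of this sequence are conjectured to be Poissonian for almost every $\alpha$ (see \cite{RS,RSZ}). The first case beyond \eqref{pair} concerns the triple correlation
$$
R_3(\alpha,N,f):=\frac1N\sum_{\substack{1\leq x,y,z\leq N\\ \text{distinct}}}\ \sum_{n_1,n_2\in\Zz}f\Big(N\big(\alpha(x^2-y^2)-n_1\big),\,N\big(\alpha(z^2-y^2)-n_2\big)\Big),
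$$
which should tend to $\int f$ for almost every $\alpha$. This has remained open; see the discussions in \cite{ABTY,TW,LRT}.

More is known if one changes the question. Rudnick, Sarnak and Zaharescu \cite{RSZ} proved that all correlations are Poissonian along a subsequence of $N$ when $\alpha$ has unusually good approximations with prime denominators, but such $\alpha$ form a null set. For almost every $\alpha$, Technau and Walker \cite{TW} evaluated the triple correlation when the scale $1/N$ is replaced by $W/N$ with
$$
W>N^{1/4+\epsilon},
$$
and Lutsko \cite{Lutsko} reached the same threshold by another method, which also covers higher orders. Faster growth helps as well. Rudnick and Zaharescu \cite{RZ} treated almost all dilates of lacunary sequences, and Lutsko, Rome and Technau \cite{LRT} showed that $\alpha n^d$ has Poissonian $k$-point correlation for almost every $\alpha$ when $d>(2k)^{4k}$. For $k=3$ this requires $d>6^{12}$.

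Our main result settles the conjecture for the triple correlation of the squares.

\begin{thm}\label{main}
For almost every $\alpha\in\Rr$ the following holds. If $f:\Rr^2\to\Rr$ is continuous with compact support, or is the indicator function of a bounded rectangle, then
$$
\lim_{N\to\infty}R_3(\alpha,N,f)=\int_{\Rr^2}f.
$$
\end{thm}

We deduce it, by the Borel--Cantelli lemma, from a bound for the set where $R_3$ deviates from its expected value. We write $\mu$ for Lebesgue measure.

\begin{thm}\label{large}
Let $f:\Rr^2\to[0,1]$ be smooth with compact support. Then, for $N\geq2$,
$$
\mu\Big\{\alpha\in[0,1]:\ \Big|R_3(\alpha,N,f)-\int_{\Rr^2}f\Big|>(\log N)^{-1/100}\Big\}\ll_f(\log N)^{-1-1/100}.
$$
\end{thm}

Here are two consequences. The first gives the third moment in the form of the Rudnick--Sarnak conjecture stated in \cite[Conjecture 1.1]{TW}. The second shows that small gaps follow the conjectured law $1-e^{-s}$ to first order in $s$.

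\begin{cor}\label{gaps}
For almost every $\alpha$ and every $s>0$, the points $\alpha n^2\in\Rr/\Zz$, $n\leq N$, have the following properties as $N\to\infty$.
\begin{enumerate}[(i)]
\item The third moment of the number of points in a uniformly random arc of length $s/N$ tends to the Poisson value $s+3s^2+s^3$.
\item The proportion of gaps between neighbouring points that have length at most $s/N$ lies between $s-s^2/2+o(1)$ and $s+o(1)$.
\end{enumerate}
\end{cor}

\subsection{Remarks}

\begin{enumerate}[(i)]
\item The exponents in Theorem \ref{large} are not optimized. What matters is that the bound is summable when $N$ runs through a geometric progression.

\item Theorem \ref{large} cannot be obtained from the variance of $R_3$. If $f(0,0)>0$, the range $\alpha\ll N^{-3}$ alone contributes $\gg N$ to the second moment. This obstruction was noted in \cite[Section 4]{RS}.

\item Our argument does not identify any particular admissible $\alpha$, and it does not reach correlations of order four. The conjecture on the full gap distribution remains open.

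\item Several of our tools are borrowed. Keeping a small prime factor inside the square in the Cauchy--Schwarz inequality goes back to Daboussi and K\'atai \cite{Katai}, and we extract that factor with Ramar\'e's weight, as Matom\"aki and Radziwi\l\l\ \cite{MR} do. Small prime factors of a summation index are also exploited in \cite{Hille}. Lemma \ref{clusters} is a variant of Erd\H{o}s's argument for the multiplication table \cite{Erdos}. Correlations are turned into congruences in \cite{RSZ,HB10,TW}. The freedom to choose the moduli of these congruences comes from Jutila's circle method \cite{Jutila}, and the use of moduli with a prescribed factorization in that method is due to Munshi \cite{Munshi}.
\end{enumerate}

\subsection{Outline of the proof}
Put $A=x^2-y^2$ and $B=z^2-y^2$, and pretend for this sketch that they are coprime and of size $N^2$. If $\alpha A$ and $\alpha B$ are within $1/N$ of integers $n_1$ and $n_2$, the determinant $h=n_2A-n_1B$ is $O(N)$ and $\alpha$ is within $N^{-3}$ of $h\overline{A}/B$ modulo one. So the Fourier coefficients of $NR_3$ resemble
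$$
N^{-3}\sum_{h\leq N}\ \sum_{x,y,z}e\big(mh\overline{A}/B\big),\qquad |m|\leq N^3.
$$
Cauchy--Schwarz in $h$, followed by the large sieve in the variable $mh$, bounds the sum of their squares over $m\neq0$ by roughly $N^2$, which is just not enough. If $h=pk$ with a moderately small prime $p$, we apply Cauchy--Schwarz to $k$ only and save a factor of about $p$. This is done in Section \ref{factorable}.

The remaining $h$, which we call sifted, include the primes and have density about $1/\log N$. Markov's inequality therefore controls them only outside a set of measure about $1/\log N$, and this is not summable over dyadic $N$. The main task is to save a further power of $\log N$.

To do so we use the fact that a typical value $B=(z-y)(z+y)$ arises from many pairs $(y,z)$. We group such pairs into about $N^2(\log N)^{-c}$ clusters and apply Cauchy--Schwarz over the clusters. This saves $(\log N)^{-c}$, provided that we can bound sharply how often two triples with the same $B$ both have sifted determinant. We replace $\alpha$ by a fraction $t/q$ with $q$ slightly larger than $N^{3/2}$, and have to sieve the solutions of a system of quadratic congruences in four variables. Poisson summation leads to complete sums $S_q$, and even square-root cancellation in each of them falls short by a factor of about $N^{1/2}$. However, $S_q$ is multiplicative in $q$ and the moduli are ours to choose. With $q=p_1p_2\ell$ the sums over $p_1$ and $p_2$ separate, and each has square-root cancellation in mean square over the dual variables (Proposition \ref{completesums}). Together they save more than $N^{1/2}$. This is the content of Section \ref{sifted}.

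\section{Preliminary results}

\subsection{Notation and standard estimates}
We write $e(\beta)=e^{2\pi i\beta}$, $\|\beta\|$ for the distance to the nearest integer, $\tau$ for the divisor function and $|\cdot|$ for the maximum norm of a vector. The value of $\epsilon>0$ may change from line to line. We fix $f$ as in Theorem \ref{large}, supported in $[-C,C]^2$ with $C\geq1$. Implied constants may depend on $f$ and $\epsilon$, and $N$ is assumed large. Put
\begin{gather*}
L=\log N,\qquad Y_0=\exp\big((\log L)^2\big),\qquad Y=\exp(L/\log L),\qquad \varrho=\frac{\log Y_0}{\log Y}=\frac{(\log L)^3}{L},\\
Q=N^{1.51},\qquad H=N^{0.51},\qquad P=N^{0.555},\qquad Z=N^{0.4},\qquad H_1=HY^{31}.
\end{gather*}
Thus $Y\ll N^{\epsilon}$ and $Q=NH=P^2Z$. Let $\mathcal I$ be the set of primes in $(Y_0,Y]$. An integer is \emph{sifted} if no prime of $\mathcal I$ divides it.

We fix a Schwartz function $\Phi\geq0$ on $\Rr^4$ with $\Phi\geq1$ on $[-1,1]^4$ and with $\widehat\Phi$ supported in $[-1,1]^4$. By a \emph{Fej\'er majorant} for the condition $\|\beta\|\ll1/X$ we mean a non-negative trigonometric polynomial of degree at most $X$, with coefficients $O(1/X)$, which is at least $1$ where the condition holds.

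We use the following known results.

\begin{enumerate}[(a)]
\item If $k_1,k_2,k_3$ are non-zero integers, the equation $k_1x_1^2+k_2x_2^2=k_3$ has $O((|k_1k_2k_3|X)^{\epsilon})$ integer solutions with $|x_i|\leq X$ \cite[Lemma 3.5]{VW}.

\item Let $\theta(\beta)=\sum_{n\leq N}e(\beta n^2)$. Then $\int_0^1|\theta|^4\ll N^{2+\epsilon}$. If $\rho$ is a reduced fraction with denominator $s$ and $\Lambda=s(1+N^2|\beta|)$, then $\theta(\rho+\beta)\ll N\Lambda^{-1/2}+\Lambda^{1/2+\epsilon}$. These follow from \cite[Lemma 2.5 and Theorem 4.1]{Vaughan} and the bounds for Gauss sums and Fresnel integrals.

\item One has $\tau(n)\ll\sum_{d\mid n,\ d\leq n^{1/250}}\tau(d)^{O(1)}$ \cite{Landreau}.

\item Let $(w_n)_{n\in\Zz}$ be non-negative and summable, and let $\mathcal S$ be a set of primes not exceeding $y$, where $y$ is large. Suppose that $\sum_{d\mid n}w_n=\mathfrak g(d)X+R_d$ for squarefree $d$ composed of primes of $\mathcal S$, where $X\geq0$ and $\mathfrak g$ is multiplicative with $0\leq\mathfrak g(p)\leq\min(2/p,1/2)$. Then the total weight of the $n$ not divisible by any prime of $\mathcal S$ is
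$$
\ll X\prod_{p\in\mathcal S}(1-\mathfrak g(p))+\sum_{d\leq y^{30}}|R_d|.
$$
This is the upper bound in the fundamental lemma of the sieve \cite[Chapter 6]{FI}.
\end{enumerate}

\subsection{A family of exponential sums}\label{sums}
Let $a,b\leq Y$ be coprime positive integers. For $\bx=(x_1,x_2,m,n)$ we define $\bF=(F_1,F_2,F_3)$ by
$$
F_1(\bx)=x_1^2-(bn-am)^2,\qquad F_2(\bx)=x_2^2-(an-bm)^2,\qquad F_3(\bx)=4abmn.
$$
For $\br\in\Zz^3$ we put
$$
D(\br)=r_1r_2r_3(r_1-r_3)(r_2-r_3)\times
\begin{cases}
1&\text{if }a\neq b,\\
r_1-r_2&\text{if }a=b=1,
\end{cases}
$$
and for $\bc\in\Zz^4$,
$$
S_q(\br,\bc):=\sum_{\substack{t\bmod q\\ (t,q)=1}}\ \sum_{\substack{\bx\bmod q\\ t\bF(\bx)\equiv\br\bmod q}}e\left(\frac{\bc\cdot\bx}{q}\right).
$$
If $(u,q)=1$, the substitution $(t,\bx)\mapsto(\overline{u}^2t,u\bx)$ shows that $S_q(\br,u\bc)=S_q(\br,\bc)$. Hence $S_q$ is real, and the Chinese remainder theorem gives
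\begin{equation}\label{mult}
S_{q_1q_2}(\br,\bc)=S_{q_1}(\br,\bc)S_{q_2}(\br,\bc)\qquad\text{if }(q_1,q_2)=1.
\end{equation}
The next proposition, which is proved in Section \ref{last}, contains all that we need about these sums.

\begin{prop}\label{completesums}
The following bounds hold uniformly in $a$ and $b$. For every prime $p>Z$,
\begin{equation}\label{pointwise}
S_p(\br,\bc)\ll
\begin{cases}
p&\text{if }p\nmid D(\br)\text{ and }\bc\not\equiv\mathbf 0\bmod p,\\
p^2&\text{always.}
\end{cases}
\end{equation}
For every set $\mathcal P$ of primes in $(P,4P]$,
\begin{equation}\label{meansquare}
\sum_{|\br|\leq H_1}\ \sum_{|\bc|\leq H_1}\Big|\sum_{p\in\mathcal P}S_p(\br,\bc)\Big|^2\ll N^{\epsilon}H^7P^3.
\end{equation}
\end{prop}

\subsection{Differences of squares}
A \emph{triple} is a vector $\bv=(x,y,z)$ of distinct integers in $[1,N]$. We attach to it
$$
A=x^2-y^2,\qquad B=z^2-y^2,\qquad g=\gcd(A,B),\qquad A_0=A/g,\qquad B_0=B/g,
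$$
and use dashes for the same quantities attached to $\bv'$. The numbers $A$, $B$ and $A-B$ are non-zero and at most $N^2$ in absolute value.

\begin{lem}\label{badtriples}
For $G\geq1$ there are $O(N^3G^{-1/6})$ triples with $|B_0|\leq N^2/G$. Moreover,
$$
\sum_{\bv}\frac{1}{\max(|A_0|,|B_0|)}\ll N^{2-1/25}.
$$
\end{lem}

\begin{proof}
If $|B_0|\leq N^2/G$, then $|B|\leq N^2G^{-1/3}$ or $g\geq G^{2/3}$. In the first case $0<|z-y|\leq NG^{-1/6}$. In the second case one of the four numbers $\gcd(x\pm y,z\pm y)$ is at least $G^{1/6}$, because $g$ divides their product. This leaves $\ll N\sum_{d\geq G^{1/6}}(N/d)^2$ triples, and the first claim follows.

Since $B_0x^2-A_0z^2=(B_0-A_0)y^2$, (a) shows that a given pair $(A_0,B_0)$ comes from $O(N^{1+\epsilon})$ triples. So the terms with $\max(|A_0|,|B_0|)\leq N^{0.95}$ contribute $O(N^{1.95+\epsilon})$. By the first claim there are $O(N^{2.85})$ terms with maximum in $(N^{0.95},N^{1.1}]$, and they contribute $O(N^{1.9})$. So do the terms with maximum above $N^{1.1}$.
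\end{proof}

Permuting the entries of a triple replaces the row vector $(A,B)$ by $(A,B)\sigma$, where $\sigma$ lies in a subgroup $\mathfrak S\subset \mathrm{GL}_2(\Zz)$ of order six. Other linear relations of small height between two triples are rare.

\begin{lem}\label{relations}
Let $K=N^{1/15}$ and let $1\leq\kappa\leq K$ be an integer. Let $\gamma$ be a non-singular $2\times2$ integer matrix with entries at most $K$ in absolute value, which is not a scalar multiple of an element of $\mathfrak S$. Then there are $O(N^{2.9})$ pairs of triples with $\kappa(A',B')=(A,B)\gamma$.
\end{lem}

\begin{proof}
The group $\mathfrak S$ induces all permutations of the three lines $A=0$, $B=0$, $A=B$, and a linear map fixing all three is scalar. Therefore one of $A'$, $B'$, $A'-B'$, viewed as a linear form in $A$ and $B$, is not proportional to any of $A$, $B$, $A-B$. After permuting $x',y',z'$, which at most doubles the bound on the entries, the relation reads
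$$
\kappa A'=\gamma_1A+\gamma_2B,\qquad \kappa B'=\gamma_3A+\gamma_4B,\qquad \gamma_3\gamma_4(\gamma_3+\gamma_4)\neq0.
$$
With $(y_1,\dots,y_5)=(x,z,y,y',z')$ this becomes $\sum a_iy_i^2=0$ and $\sum b_iy_i^2=\kappa x'^2$, where the vectors $(a_i,b_i)$ are
$$
(\gamma_3,\gamma_1),\quad(\gamma_4,\gamma_2),\quad(-\gamma_3-\gamma_4,-\gamma_1-\gamma_2),\quad(\kappa,\kappa),\quad(-\kappa,0).
$$
Let $R=N^{1/6}$. A prime $p\in(R,2R]$ divides neither $\det\gamma$ nor any $a_i$. So modulo $p$ the first three vectors are pairwise independent, and so are the last two.

We apply Heath-Brown's square sieve \cite{HB84}. For any solution, the Legendre symbol of $\kappa\sum b_iy_i^2$ equals $1$ for all but at most six primes in $(R,2R]$. We square the sum of these symbols and sum over all solutions of $\sum a_iy_i^2=0$ in $[1,N]^5$, of which there are $O(N^{3+\epsilon})$ by (b) and H\"older's inequality. For $k=pp'$ with $p\neq p'$ we expand the Jacobi symbol modulo $k$ in additive characters. The number to be bounded is then
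\begin{equation}\label{sqsieve}
\ll \frac{N^{3+\epsilon}}{R}+\max_{k=pp'}\ \max_{(j,k)=1}\ k^{1/2}\int_0^1\prod_{i=1}^5\big|\theta(a_i\alpha+b_ij/k)\big|\,d\alpha.
\end{equation}
By Dirichlet's theorem $\alpha=\rho+\beta$, where $\rho$ has denominator $s\leq N$ and $|\beta|\leq1/(sN)$. Let $s_i(\rho)\leq sk$ be the denominator of $a_i\rho+b_ij/k$. By (b),
$$
\theta(a_i\alpha+b_ij/k)\ll Ns_i(\rho)^{-1/2}(1+N^2|\beta|)^{-1/2}+(kKN)^{1/2}N^{\epsilon}.
$$
Where the second term dominates for some $i$, we estimate the other four factors by the fourth moment. The integral in \eqref{sqsieve} is thus
$$
\ll (kK)^{1/2}N^{5/2+\epsilon}+N^3\sum_{\rho\in\Qq/\Zz}\ \prod_{i=1}^5s_i(\rho)^{-1/2}.
$$

The last sum factors according to the splitting of $\Qq/\Zz$ into its $p$-part, its $p'$-part and its part prime to $k$. The factor prime to $k$ is $\ll\sum_{s\geq1}s(K/s)^{5/2}\ll K^{5/2}$. In the $p$-part, the $\rho$ with denominator $p^{\nu}$, $\nu\geq2$, contribute at most $p^{-3\nu/2}$. If the denominator divides $p$, then all five $s_i$ are divisible by $p$, except for at most five values of $\rho$. For these, at least three of the $s_i$ are divisible by $p$, by the independence noted above. So the $p$-part is $O(p^{-3/2})$, and likewise for $p'$. As $k\asymp N^{1/3}$, the expression \eqref{sqsieve} is
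$$
\ll N^{17/6+\epsilon}+kK^{1/2}N^{5/2+\epsilon}+K^{5/2}N^3k^{-1}\ll N^{43/15+\epsilon}\ll N^{2.9}.\qedhere
$$
\end{proof}

Next we group together pairs that have the same value of $z^2-y^2$.

\begin{lem}\label{clusters}
All but $O(N^2L^{-1/25})$ of the pairs $(y,z)$ of distinct integers in $[1,N]$ can be partitioned into $O(N^2L^{-1/25})$ sets, called \emph{clusters}, with the following property. If $(y,z)$ and $(y',z')$ lie in the same cluster, there are coprime positive integers $a,b\leq Y$ and integers $m,n$ such that
\begin{equation}\label{swap}
z-y=am,\qquad z+y=bn,\qquad z'-y'=bm,\qquad z'+y'=an.
\end{equation}
\end{lem}

\begin{proof}
Let $L_1=L^{0.95}$. Write a non-zero integer as $k=k^{\flat}k^{\sharp}$, where $k^{\flat}$ is its largest positive divisor composed of primes $\leq e^{L_1}$. Put $u=z-y$, $w=z+y$ and $s=(uw)^{\flat}$, and let $\Omega$ count prime factors with multiplicity. We discard the pairs with $s>Y$ or $\Omega(s)<\frac32\log L_1$. We have
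$$
\sum_{k\leq2N}\log k^{\flat}\ll NL_1,\qquad \sum_{k\leq2N}(3/4)^{\Omega(k^{\flat})}\ll NL_1^{-1/4},
$$
the second bound by \cite[Theorem 01]{HT}. So the number of discarded pairs is
$$
\ll N^2L_1/\log Y+N^2L_1^{-\frac12+\frac32\log\frac43}\ll N^2L^{-1/25}.
$$

The clusters are the non-empty fibres of the map $(y,z)\mapsto(s,u^{\sharp},w^{\sharp})$ on the remaining pairs. Within a fibre $uw=u'w'$ and $u/u'=u^{\flat}/u'^{\flat}$. Writing this ratio as $a/b$ in lowest terms gives \eqref{swap}.

For a given $s\leq Y$ we have $|u^{\sharp}|\leq N$ and $w^{\sharp}\leq\min(2N,N^2/(s|u^{\sharp}|))$. By (d), when $X\geq N/Y$ there are $O(X/L_1)$ integers up to $X$ free of primes $\leq e^{L_1}$. Splitting the range $N/s<|u^{\sharp}|\leq N$ dyadically, we find $O(N^2L/(sL_1^2))$ possibilities for $(u^{\sharp},w^{\sharp})$. The sum of $1/s$ over the admissible $s$ is at most
$$
L_1^{-\frac32\log\frac32}\prod_{p\leq e^{L_1}}\Big(1-\frac{3}{2p}\Big)^{-1}\ll L_1^{0.9}.
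$$
Hence there are $O(N^2LL_1^{-1.1})=O(N^2L^{-0.045})$ clusters.
\end{proof}

\section{Determinants with a small prime factor}\label{factorable}

For a triple $\bv$ and a bounded function $\psi$ on $\Zz$, let
$$
T_{\bv}(\alpha;\psi):=\sum_{n_1,n_2\in\Zz}\psi(n_2A_0-n_1B_0)\,f\big(N(\alpha A-n_1),N(\alpha B-n_2)\big),
$$
so that $NR_3(\alpha,N,f)=\sum_{\bv}T_{\bv}(\alpha;1)$. Fix integers $\nu_1,\nu_2$ with $\nu_2A_0-\nu_1B_0=1$ and put $\xi_{\bv}=\nu_2/B_0$. We substitute $(n_1,n_2)=h(\nu_1,\nu_2)+j(A_0,B_0)$. With $\beta=g\alpha-h\xi_{\bv}-j$ we have $\alpha A-n_1=A_0\beta+h/B_0$ and $\alpha B-n_2=B_0\beta$. Hence
\begin{equation}\label{Tv}
T_{\bv}(\alpha;\psi)=\sum_{h,j\in\Zz}\psi(h)\,\phi_{\bv}\Big(\frac hN,\,N^3(g\alpha-h\xi_{\bv}-j)\Big),
\end{equation}
where
$$
\phi_{\bv}(s_1,s_2):=f\Big(\frac{N^2}{B_0}s_1+\frac{A_0}{N^2}s_2,\ \frac{B_0}{N^2}s_2\Big).
$$
In particular,
\begin{equation}\label{mean}
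\int_0^1T_{\bv}(\alpha;\psi)\,d\alpha=\frac{1}{N|B_0|}\int_{\Rr}\sum_{h\in\Zz}\psi(h)f\Big(\frac{Nh+sA_0}{B_0},s\Big)ds.
\end{equation}

For $\psi=1$ this is $\ll N^{-2}+(N|B_0|)^{-1}$, and by symmetry the same bound holds with $A_0$ in place of $B_0$. Call a triple \emph{good} if $|B_0|\geq N^2L^{-30}$; then $g\leq L^{30}$. Let $T_{\mathrm{bad}}(\alpha)$ be the sum of $T_{\bv}(\alpha;1)$ over the other triples. Lemma \ref{badtriples} shows that there are $O(N^3L^{-5})$ of them and that
\begin{equation}\label{Tbad}
\int_0^1T_{\mathrm{bad}}(\alpha)\,d\alpha\ll NL^{-5}.
\end{equation}

Let $\psi_0$ be the indicator function of the sifted integers. With $\omega(k)$ denoting the number of primes of $\mathcal I$ that divide $k$, put
$$
\psi_1(h):=\sum_{\substack{pk=h\\ p\in\mathcal I,\ k\neq0}}\frac{1}{1+\omega(k)},\qquad \psi_2:=1-\psi_0-\psi_1.
$$
Then $0\leq\psi_2\leq1$, and $\psi_2(h)=0$ unless $p^2\mid h$ for some $p\in\mathcal I$. Setting $T_i(\alpha):=\sum_{\bv\text{ good}}T_{\bv}(\alpha;\psi_i)$, we have
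\begin{equation}\label{split}
NR_3(\alpha,N,f)=T_{\mathrm{bad}}(\alpha)+T_0(\alpha)+T_1(\alpha)+T_2(\alpha).
\end{equation}
For a good triple and fixed $s$, the variable $h$ in \eqref{mean} runs over an interval of length $2C|B_0|/N\geq NL^{-30}$. So \eqref{mean} equals $N^{-2}(\int f+O(L^{30}/N))$ for $\psi=1$. It is $O(\varrho N^{-2})$ for $\psi=\psi_0$, by (d), and $O(Y_0^{-1}N^{-2})$ for $\psi=\psi_2$. Therefore
\begin{equation}\label{means}
\int_0^1T_2(\alpha)\,d\alpha\ll NL^{-5},\qquad \overline{T}_1:=\int_0^1T_1(\alpha)\,d\alpha=N\int_{\Rr^2}f+O(N\varrho).
\end{equation}

In the rest of this section we show that $T_1$ stays close to its mean.

\begin{prop}\label{T1}
We have
$$
\int_0^1\big|T_1(\alpha)-\overline{T}_1\big|\,d\alpha\ll NL^{-5}.
$$
\end{prop}

The arithmetic input is the following mean value estimate.

\begin{lem}\label{E}
Let $\mathcal V$ be a set of good triples with the same value of $g$, and let $\mathcal P$ be a set of primes in $(\Pi,2\Pi]$, where $1\leq\Pi\leq Y$. Put $E(n):=\sum_{p\in\mathcal P}\sum_{\bv\in\mathcal V}e(np\xi_{\bv})$. Then, for $N^4/\Pi\leq\Lambda\leq N^5$,
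$$
\sum_{1\leq n\leq\Lambda}\tau(n)|E(n)|^2\ll\Lambda\Pi N^3L^{O(1)}.
$$
\end{lem}

\begin{proof}
By (c) it suffices to show that $\sum_{1\leq n\leq\Lambda/d}|E(dn)|^2\ll(\Lambda/d)\Pi N^3L^2$ for $d\leq N^{1/50}$. Insert a majorant in $n$ whose Fourier transform is supported in $[-d/\Lambda,d/\Lambda]$ and apply Poisson summation. The sum is then $\ll\Lambda/d$ times the number of quadruples $(p,p',\bv,\bv')$ such that
$$
dp\xi_{\bv}-j=dp'\xi_{\bv'}+\eta\qquad\text{for some }j\in\Zz\text{ and }|\eta|\leq d\Pi N^{-4}.
$$
For such a quadruple consider the integer matrices
$$
\mathsf M=\begin{pmatrix}dp\nu_1-jA_0&dp\nu_2-jB_0\\ A_0&B_0\end{pmatrix},\qquad
\mathsf M'=\begin{pmatrix}dp'\nu_1'&dp'\nu_2'\\ A_0'&B_0'\end{pmatrix},
$$
of determinants $-dp$ and $-dp'$. Then $\gamma:=dp\,\mathsf M^{-1}\mathsf M'$ is integral with determinant $d^2pp'$. Comparing second rows in $\mathsf M\gamma=dp\,\mathsf M'$ and using $g=g'$, we get
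$$
dp\,(A',B')=(A,B)\gamma.
$$
In both matrices, subtract $dp'\xi_{\bv'}$ times the second row from the first. This leaves $\gamma$ unchanged and turns the first rows into $(\eta A_0-dp/B_0,\ \eta B_0)$ and $(-dp'/B_0',\ 0)$, which are $O(d\Pi L^{30}N^{-2})$. The second rows are $O(N^2)$. Hence the entries of $\gamma=-\operatorname{adj}(\mathsf M)\mathsf M'$ are $O(d\Pi L^{30})$.

By Lemma \ref{relations}, the number of quadruples for which $\gamma$ is not a scalar multiple of an element of $\mathfrak S$ is $\ll\Pi^2(d\Pi L^{30})^4N^{2.9}\ll N^3$. In the other case $\gamma/(dp)\in\pm\mathfrak S$, since $(A_0,B_0)$ and $(A_0',B_0')$ are primitive. Taking determinants gives $p=p'$. Also $(A',B')=\pm(A,B)$ after a permutation of $\bv'$, which leaves $O(\tau(|B|))$ choices of $\bv'$ for each $\bv$. These quadruples number
$$
\ll\Pi\sum_{\bv}\tau(|z-y|)\tau(z+y)\ll\Pi N^3L^2.\qedhere
$$
\end{proof}

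\begin{proof}[Proof of Proposition \ref{T1}]
Let $\Delta=L^{-100}$. Partition the good triples into $L^{O(1)}$ sets $\mathcal V$, on each of which $g$ is constant and $A_0,B_0$ vary by at most $\Delta N^2$. Partition $\mathcal I$ into $L^{O(1)}$ sets $\mathcal P\subset(\Pi,(1+\Delta)\Pi]$ with $Y_0\leq\Pi\leq Y$.

For a good triple, $\phi_{\bv}$ is supported in $|s_1|\leq2C$, $|s_2|\leq CL^{30}$, and its derivatives in $s_2$ are $O(1)$. For each $\mathcal V$, let $\phi$ be the function attached to one of its members. If $\bv\in\mathcal V$ and $p\in\mathcal P$, then
$$
\phi_{\bv}(pk/N,s)-\phi(\Pi k/N,s)\ll\Delta L^{60},
$$
and the difference vanishes unless $k\ll N/p$ and $s\ll L^{30}$. By \eqref{Tv}, $T_1(\alpha)$ is therefore the sum over $\mathcal V$ and $\mathcal P$ of the functions $U(g\alpha)$, where
$$
U(\alpha):=\sum_{k\neq0}\frac{1}{1+\omega(k)}\sum_{p\in\mathcal P}\sum_{\bv\in\mathcal V}\sum_{j\in\Zz}\phi\Big(\frac{\Pi k}{N},\,N^3(\alpha-pk\xi_{\bv}-j)\Big),
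$$
up to an error of $L^1$-norm $\ll\Delta L^{90}\sum_{p\in\mathcal I}N/p\ll NL^{-9}$.

The Fourier coefficients of $U$ are
$$
\widehat U(m)=\frac{1}{N^3}\sum_{k\neq0}\frac{E(-km)}{1+\omega(k)}\int_{\Rr}\phi\Big(\frac{\Pi k}{N},s\Big)e\Big(-\frac{ms}{N^3}\Big)ds.
$$
The integral is $O(L^{30}(1+|m|/N^3)^{-3})$ and vanishes unless $|k|\leq2CN/\Pi$. We apply Cauchy--Schwarz in $k$ and put $n=|km|$, obtaining
$$
\sum_{m\neq0}|\widehat U(m)|^2\ll\frac{L^{60}}{N^5\Pi}\sum_{n\geq1}\Big(1+\frac{n\Pi}{N^4}\Big)^{-6}\tau(n)|E(n)|^2\ll\frac{N^2L^{O(1)}}{\Pi}.
$$
Here we used Lemma \ref{E} in dyadic ranges for $n\leq N^5$, and the trivial bound $E(n)\ll\Pi N^3$ for larger $n$. Since $\Pi\geq Y_0$ exceeds any fixed power of $L$, the proposition follows from Parseval's identity on summing over $\mathcal V$ and $\mathcal P$.
\end{proof}

\section{A second moment over clusters}\label{sifted}

We say that a good triple is \emph{active} at $\alpha$ if there are integers $n_1,n_2$ such that
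$$
|\alpha A-n_1|\leq C/N,\qquad|\alpha B-n_2|\leq C/N,\qquad n_2A-n_1B\text{ is sifted}.
$$
These integers are unique. As $g\leq Y_0$, the last condition says that $n_2A_0-n_1B_0$ is sifted, so $T_0(\alpha)$ is at most the number of active triples. Applying \eqref{mean} to the indicator function of $[-C,C]^2$ and using (d), we see that for each good triple
\begin{equation}\label{active}
\mu\{\alpha\in[0,1]:\ \bv\text{ is active at }\alpha\}\ll\varrho N^{-2}.
\end{equation}
For a cluster $\fc$ from Lemma \ref{clusters}, let $\mathcal N_{\fc}(\alpha)$ be the number of active triples with $(y,z)\in\fc$.

\begin{prop}\label{second}
There is a set $\mathfrak A\subset[0,1]$ with $\mu(\mathfrak A)=1-O(N^{-1/100})$ such that
$$
\int_{\mathfrak A}\sum_{\fc}\mathcal N_{\fc}(\alpha)^2\,d\alpha\ll\frac{N(\log L)^5}{L}.
$$
\end{prop}

\subsection{Passing to factorable moduli}
For $1\leq j\leq31$ let $\mathcal Q_j$ be the set of products $q=p_1p_2\ell$ of three primes with
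$$
P<p_1\leq2P,\qquad 2P<p_2\leq4P,\qquad 2^{j-1}Z<\ell\leq2^jZ.
$$
Then $2Q<q\ll Q$, and the sum $J_j$ of Euler's function over $\mathcal Q_j$ satisfies $J_j\asymp Q\,\#\mathcal Q_j\gg Q^2L^{-3}$. Following Jutila \cite{Jutila}, put
$$
I_j(\alpha):=\frac{N^3}{2J_j}\#\big\{(q,t):\ q\in\mathcal Q_j,\ t\in\Zz,\ (t,q)=1,\ |\alpha-t/q|\leq N^{-3}\big\}.
$$
This function has mean $1$. A Ramanujan sum modulo $q$ at $m$ is at most $\gcd(q,m)$ in absolute value, so for $m\neq0$ we have $\widehat I_j(m)\ll L^3Q^{-1}\tau(|m|)\min(1,N^3/|m|)$. Hence
$$
\int_0^1|I_j(\alpha)-1|^2d\alpha\ll N^{3+\epsilon}Q^{-2}\ll N^{-1/100}.
$$
We let $\mathfrak A$ be the set of $\alpha\in[0,1]$ with $I_j(\alpha)\geq1/2$ for all $j$. It has the required measure.

The sum $\sum_{\fc}\mathcal N_{\fc}(\alpha)^2$ counts ordered pairs $(\bv,\bv')$ of active triples from the same cluster. By \eqref{active}, the pairs with $\bv=\bv'$ contribute $O(N\varrho)$ to its integral. To a pair with $\bv\neq\bv'$ we attach $a,b,m,n$ as in \eqref{swap}, and put $\bx=(2x,2x',m,n)$ and $M=\max(a,b)$. The pair is determined by $a,b,\bx$. In the notation of Section \ref{sums} we have $B=B'$, $\bF(\bx)=4(A,A',B)$ and
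\begin{equation}\label{box}
|x_1|,|x_2|\leq2N,\qquad|m|,|n|\leq2N/M.
\end{equation}
If $a=b$, then $(y,z)=(y',z')$ and so $A\neq A'$. Thus $D(\bF(\bx))$ is always a non-zero integer of size $O(N^{12})$, and it has at most $30$ prime factors exceeding $Z$. We may therefore assign to the pair an index $j\leq31$ such that no prime in $(2^{j-1}Z,2^jZ]$ divides $D(\bF(\bx))$.

Fix $a,b,j$, and let $V(\alpha)$ count the pairs with these parameters in which both triples are active at $\alpha$. Suppose that such a pair is counted at some $\alpha$ with $|\alpha-t/q|\leq N^{-3}$, where $q=p_1p_2\ell\in\mathcal Q_j$ and $(t,q)=1$. Let $n_1,n_1',n_2$ be the integers nearest to $\alpha A,\alpha A',\alpha B$, and set
$$
\br:=4\,(tA-n_1q,\ tA'-n_1'q,\ tB-n_2q).
$$
Since $D$ is homogeneous, we have, for a constant $C_1$ depending only on $C$,
\begin{equation}\label{cong}
t\bF(\bx)\equiv\br\bmod q,\qquad|\br|\leq C_1H,\qquad\ell\nmid D(\br).
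\end{equation}
Moreover $r_1F_3-r_3F_1=16q(n_2A-n_1B)$ and $r_2F_3-r_3F_2=16q(n_2A'-n_1'B)$. Therefore
$$
G_{\br}(\bx):=\big(r_1F_3(\bx)-r_3F_1(\bx)\big)\big(r_2F_3(\bx)-r_3F_2(\bx)\big)
$$
is sifted. Let $\mathcal M$ be the number of $(q,t,\br,\bx)$ with $q\in\mathcal Q_j$, $t\in(\Zz/q\Zz)^{\times}$, $\br\in\Zz^3$ and $\bx\in\Zz^4$ such that \eqref{box} and \eqref{cong} hold and $G_{\br}(\bx)$ is sifted. We have shown that
\begin{equation}\label{transfer}
\int_{\mathfrak A}V(\alpha)\,d\alpha\leq2\int_0^1I_j(\alpha)V(\alpha)\,d\alpha\leq\frac{2\mathcal M}{J_j}.
\end{equation}

\subsection{Sieving the congruences}
We now prove that
\begin{equation}\label{Mbound}
\mathcal M/J_j\ll N\varrho^2M^{-2}+N^{1-1/50}.
\end{equation}
Since $q/H\geq2N$, the indicator function of \eqref{box} is at most
$$
W_q(\bx):=\Phi\Big(\frac{Hx_1}{q},\frac{Hx_2}{q},\frac{HMm}{q},\frac{HMn}{q}\Big).
$$
Fix $\br$ with $|\br|\leq C_1H$ and $D(\br)\neq0$, and let $\mathcal Q(\br)$ be the set of $q\in\mathcal Q_j$ with $\ell\nmid D(\br)$. This condition does not involve $p_1$ or $p_2$. These two primes cannot divide $D(\br)$ either, because its linear factors are non-zero and smaller than $P$ in absolute value.

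We sieve by the primes of $\mathcal I$ that do not divide $abD(\br)$. For a squarefree product $d$ of such primes let
$$
\mathcal A_d(\br):=\sum_{q\in\mathcal Q(\br)}\ \sum_{\substack{t\bmod q\\(t,q)=1}}\ \sum_{\substack{t\bF(\bx)\equiv\br\bmod q\\ d\mid G_{\br}(\bx)}}W_q(\bx),\qquad
\mathfrak g(d;\bc):=\frac{1}{d^4}\sum_{\substack{\bx\bmod d\\ d\mid G_{\br}(\bx)}}e\Big(\frac{\bc\cdot\bx}{d}\Big).
$$
Like $S_q(\br,\bc)$, the sum $\mathfrak g(d;\bc)$ is unchanged when $\bc$ is multiplied by a unit. So Poisson summation modulo $qd$ and the Chinese remainder theorem give
\begin{equation}\label{poisson}
\mathcal A_d(\br)=\frac{1}{H^4M^2}\sum_{\bc\in\Zz^4}\widehat\Phi\Big(\frac{c_1}{Hd},\frac{c_2}{Hd},\frac{c_3}{HMd},\frac{c_4}{HMd}\Big)\,\mathfrak g(d;\bc)\sum_{q\in\mathcal Q(\br)}S_q(\br,\bc).
\end{equation}
We scaled $W_q$ with $q$ so that the weight here would not depend on $q$. Write $\mathcal A_d(\br)=\mathfrak g(d;\mathbf 0)X(\br)+R_d(\br)$, where the first term is the contribution of $\bc=\mathbf 0$. By \eqref{mult} and \eqref{pointwise},
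\begin{equation}\label{X}
\sum_{\br}X(\br)\ll H^3\cdot H^{-4}M^{-2}Q^2\,\#\mathcal Q_j\ll NM^{-2}J_j.
\end{equation}

Modulo an odd prime $p\nmid abD(\br)$, the two factors of $G_{\br}$ are $-r_3(x_i^2-f_i(m,n))$ for $i=1,2$, where
\begin{equation}\label{fi}
f_1=(bn-am)^2+4ab\frac{r_1}{r_3}mn,\qquad f_2=(an-bm)^2+4ab\frac{r_2}{r_3}mn.
\end{equation}
The discriminant of $f_i$ is $16a^2b^2r_i(r_i-r_3)/r_3^2$, which is non-zero modulo $p$. A non-degenerate ternary quadratic form has $p^2$ zeros. So each factor vanishes at $p^3$ points of $\Ff_p^4$, and both vanish at no more than $4p^2$ points. This gives $2/p-4/p^2\leq\mathfrak g(p;\mathbf 0)\leq2/p$. The reciprocals of the primes of $\mathcal I$ dividing $abD(\br)$ sum to $O(L/Y_0)$. Hence the product of $1-\mathfrak g(p;\mathbf 0)$ over the sieving primes is $O(\varrho^2)$, and (d) yields
\begin{equation}\label{aftersieve}
\mathcal M\ll\varrho^2\sum_{\br}X(\br)+\sum_{d\leq Y^{30}}\sum_{\br}|R_d(\br)|.
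\end{equation}

For $d\leq Y^{30}$, only vectors with $0<|\bc|\leq H_1$ contribute to $R_d(\br)$. As $H_1<P$, they are non-zero modulo $p_1$ and $p_2$. If $\bc\equiv\mathbf 0\bmod\ell$, then $S_q\ll P^2Z^2$ by \eqref{pointwise}. There are $O(QH^3(H_1/Z)^4)$ such choices of $(q,\br,\bc)$, so they contribute $O(N^{\epsilon}H^3P^4Z^{-1})$ to $\sum_{\br}|R_d(\br)|$. In all other terms $S_{\ell}\ll Z$. By \eqref{mult}, Cauchy--Schwarz and \eqref{meansquare}, they contribute
$$
\ll\frac{Z^2}{H^4}\sum_{|\br|,|\bc|\leq H_1}\Big|\sum_{p_1}S_{p_1}(\br,\bc)\Big|\,\Big|\sum_{p_2}S_{p_2}(\br,\bc)\Big|\ll N^{\epsilon}H^3P^3Z^2.
$$
Now $H^3P^4Z^{-1}=N^{3.35}$ and $H^3P^3Z^2=N^{3.995}$, whereas $J_j\gg N^{3.02}L^{-3}$. So the last sum in \eqref{aftersieve} is $O(N^{1-1/40+\epsilon}J_j)$. With \eqref{X}, this proves \eqref{Mbound}.

Finally we sum \eqref{transfer} over $j\leq31$ and $a,b\leq Y$. Since $\sum_{a,b\leq Y}M^{-2}\ll\log Y$, we obtain
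$$
\int_{\mathfrak A}\sum_{\fc}\mathcal N_{\fc}(\alpha)^2\,d\alpha\ll N\varrho+N\varrho^2\log Y+Y^2N^{1-1/50}\ll\frac{N(\log L)^5}{L},
$$
which is Proposition \ref{second}.

\section{Proofs of the main results}

\begin{proof}[Proof of Theorem \ref{large}]
Let $\eta=L^{-1/100}/10$. By \eqref{Tbad}, \eqref{means}, Proposition \ref{T1} and Markov's inequality, each of $T_{\mathrm{bad}}$, $T_2$ and $|T_1-N\int f|$ is at most $\eta N$ outside a set of measure $O(L^{-4})$. In view of \eqref{split}, it remains to bound $T_0$. We have
$$
T_0(\alpha)\leq T_0'(\alpha)+\sum_{\fc}\mathcal N_{\fc}(\alpha),
$$
where $T_0'$ counts the active triples whose pair $(y,z)$ lies in no cluster. By Lemma \ref{clusters} and \eqref{active}, $\int_0^1T_0'\ll N\varrho L^{-1/25}$. So $T_0'\leq\eta N$ outside a set of measure $O(L^{-1-1/100})$.

Let $B_{\fc}$ be the common value of $z^2-y^2$ on the cluster $\fc$. Let $\mathcal F$ be a Fej\'er majorant of degree at most $N$ for $\|\beta\|\leq C/N$. The number of clusters with $\mathcal N_{\fc}(\alpha)\neq0$ is at most
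$$
\mathcal G(\alpha):=\sum_{\fc}\mathcal F(\alpha B_{\fc}).
$$
By Lemma \ref{clusters}, the mean of $\mathcal G$ is $O(NL^{-1/25})$. By the divisor bound its other Fourier coefficients are $O(N^{-1+\epsilon})$, and they vanish at frequencies beyond $N^3$. So its variance is $O(N^{1+\epsilon})$. Hence $\mathcal G\ll NL^{-1/25}$ on a set $\mathfrak A'\subset\mathfrak A$ of measure $1-O(N^{-1/100})$. By Cauchy--Schwarz and Proposition \ref{second},
$$
\int_{\mathfrak A'}\Big(\sum_{\fc}\mathcal N_{\fc}(\alpha)\Big)^2d\alpha\leq\int_{\mathfrak A'}\mathcal G(\alpha)\sum_{\fc}\mathcal N_{\fc}(\alpha)^2\,d\alpha\ll N^2L^{-1-1/25}(\log L)^5.
$$
Consequently $\sum_{\fc}\mathcal N_{\fc}\leq\eta N$ outside a set of measure
$$
\ll N^{-1/100}+L^{-1-1/50}(\log L)^5\ll L^{-1-1/100}.
$$
Away from all these sets, $|R_3(\alpha,N,f)-\int f|\leq5\eta<L^{-1/100}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
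Let $\mathcal B$ be a bounded rectangle and $0<\delta<1/10$. Choose smooth compactly supported functions $f_{\pm}:\Rr^2\to[0,1]$, with integrals $\operatorname{vol}(\mathcal B)+O_{\mathcal B}(\delta)$, such that
$$
f_-(\lambda\mathbf s)\leq1_{\mathcal B}(\mathbf s)\leq f_+(\lambda\mathbf s)\qquad\text{for all }\mathbf s\in\Rr^2\text{ and }|\lambda-1|\leq2\delta.
$$
Put $N_i=\lfloor(1+\delta)^i\rfloor$. The bound of Theorem \ref{large} is summable along this sequence, so $R_3(\alpha,N_i,f_{\pm})\to\int f_{\pm}$ for almost every $\alpha$. For large $i$ and $N_i\leq N\leq N_{i+1}$,
$$
N_iR_3(\alpha,N_i,f_-)\leq NR_3(\alpha,N,1_{\mathcal B})\leq N_{i+1}R_3(\alpha,N_{i+1},f_+).
$$
Letting $\delta\to0$ along a sequence, we get $R_3(\alpha,N,1_{\mathcal B})\to\operatorname{vol}(\mathcal B)$ for almost every $\alpha$. This holds simultaneously for all rectangles with rational vertices. The theorem follows by approximating from above and below with step functions.
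\end{proof}

\begin{proof}[Proof of Corollary \ref{gaps}]
Let $W$ be the number of points in the random arc. Its mean is $s$, and the mean of $W(W-1)$ tends to $s^2$ by \eqref{pair}. For large $N$ the mean of $W(W-1)(W-2)$ is $R_3(\alpha,N,f)$ with $f(s_1,s_2)=\max(0,s-\operatorname{diam}\{0,s_1,s_2\})$, whose integral is $s^3$. This gives (i).

For (ii), let $k_y$ be the number of points in the arc $(\alpha y^2,\alpha y^2+s/N]$. By \eqref{pair} and Theorem \ref{main}, the averages of $k_y$ and $k_y(k_y-1)$ over $y\leq N$ tend to $s$ and $s^2$. The claim follows from $k_y-\frac12k_y(k_y-1)\leq1_{k_y\geq1}\leq k_y$.
\end{proof}

\section{Estimates for the sums $S_p$}\label{last}

It remains to prove Proposition \ref{completesums}. A prime $p>Z$ does not divide $2ab$, and it does not divide $a^4-b^4$ unless $a=b$.

\subsection{The pointwise bounds}
We work in $\Ff_p$. If $\br=\mathbf 0$, then $\bF(\bx)=\mathbf 0$. This forces $mn=0$ and determines $x_1^2$ and $x_2^2$, so there are $O(p)$ vectors $\bx$ and $S_p\ll p^2$.

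Let $\br\neq\mathbf 0$. Then $t$ is determined by $\bx$, so that
\begin{equation}\label{cone}
S_p(\br,\bc)=\sum_{\bx\in\mathcal C}e\Big(\frac{\bc\cdot\bx}{p}\Big),\qquad\mathcal C:=\{\bx\in\Ff_p^4:\ \bF(\bx)\in\Ff_p^{\times}\br\}.
\end{equation}
If $r_3\neq0$, the points of $\mathcal C$ satisfy $mn\neq0$ and $x_i^2=f_i(m,n)$, with $f_i$ as in \eqref{fi}. If $r_3=0$, they satisfy $mn=0$ and $r_2F_1=r_1F_2$, and the latter equation determines one of $x_1^2,x_2^2$ in terms of the other three variables. In both cases $\#\mathcal C\ll p^2$, which gives the second bound in \eqref{pointwise}.

The set $\mathcal C$ is a union of $O(p)$ lines with the origin removed. Such a line contributes $p-1$ to \eqref{cone} if it is orthogonal to $\bc$, and $-1$ otherwise. For the first bound it is therefore enough to show that $O(1)$ of the lines are orthogonal to $\bc$ when $D(\br)\neq0$ and $\bc\neq\mathbf 0$. With $\lambda=c_3m+c_4n$, on any such line we have
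\begin{equation}\label{quartic}
(\lambda^2-c_1^2f_1-c_2^2f_2)^2-4c_1^2c_2^2f_1f_2=0.
\end{equation}
The forms $f_1,f_2$ have non-zero discriminants. They are not proportional, since this would force $a^4=b^4$ in $\Ff_p$, hence $a=b=1$, and then $r_1=r_2$. So none of $f_1$, $f_2$, $f_1f_2$ is a square in $\overline{\Ff}_p[m,n]$. It follows that the binary quartic \eqref{quartic} is not identically zero if $(c_1,c_2)\neq(0,0)$. If $c_1=c_2=0$, it equals $\lambda^4$, which is also non-zero. Thus there are at most four ratios $(m:n)$, and each gives at most four lines. This proves \eqref{pointwise}.

\subsection{The mean square}
In \eqref{meansquare} we majorize the condition $|\bc|\leq H_1$ by $\Phi(\bc/H_1)$ and expand the square as a sum over $p,p'\in\mathcal P$.

Consider first a term with $p=p'$. Since $2H_1<p$, the weights $\Phi(\bc/H_1)$ sum to $O(1)$ over each residue class modulo $p$, and $p\mid D(\br)$ only if $D(\br)=0$. Hence
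$$
\sum_{\bc\in\Zz^4}\Phi(\bc/H_1)S_p(\br,\bc)^2\ll
\begin{cases}
H_1^4p^2+p^4&\text{if }D(\br)\neq0,\\
p^6&\text{if }D(\br)=0,\ \br\neq\mathbf 0,\\
H_1^4p^4&\text{if }\br=\mathbf 0.
\end{cases}
$$
The first and third cases use \eqref{pointwise}. The second, which occurs for $O(H_1^2)$ vectors $\br$, is Parseval's identity applied to \eqref{cone}. So the diagonal terms contribute
$$
\ll N^{\epsilon}\big(H^7P^3+H^2P^7+H^4P^5\big)\ll N^{\epsilon}H^7P^3.
$$

Now let $p\neq p'$ and $q=pp'$, so that $P^2<q\leq16P^2$. By \eqref{mult} and Poisson summation,
$$
\sum_{\bc\in\Zz^4}\Phi(\bc/H_1)S_p(\br,\bc)S_{p'}(\br,\bc)=H_1^4\sum_{\substack{t\bmod q\\(t,q)=1}}\ \sum_{\substack{\bx\in\Zz^4\\ t\bF(\bx)\equiv\br\bmod q}}\widehat\Phi\Big(-\frac{H_1\bx}{q}\Big).
$$
Put $X=16P^2/H_1=16N^{0.6}Y^{-31}$. Only vectors with $|\bx|\leq X$ occur on the right. For given $q,t,\bx$ there is at most one $\br$ with $|\br|\leq H_1$, and there is none unless $\|tF_i(\bx)/q\|\leq16/X$ for $i=1,2,3$. The reduced fractions $t/q$ are spaced at least $(16P^2)^{-2}$ apart modulo one. Moving $t/q$ by that amount changes $tF_i(\bx)/q$ by $O(Y^2X^2P^{-4})$, which is $o(1/X)$. Therefore the off-diagonal terms contribute
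$$
\ll H_1^4P^4\int_0^1\#\big\{|\bx|\leq X:\ \|\alpha F_i(\bx)\|\leq17/X\text{ for }i=1,2,3\big\}\,d\alpha\ll H_1^4P^4X^{-3}\mathcal Z.
$$
In the last step we used three Fej\'er majorants, and $\mathcal Z$ is the number of solutions of
$$
\bk\cdot\bF(\bx)=0,\qquad\bk\in\Zz^3,\quad\bx\in\Zz^4,\quad|\bk|,|\bx|\leq X.
$$
We claim that
\begin{equation}\label{Zbound}
\mathcal Z\ll N^{\epsilon}X^{9/2}.
\end{equation}
Granting this, the off-diagonal terms are $O(N^{5.16+\epsilon})$. Since $H^7P^3=N^{5.235}$, the bound \eqref{meansquare} follows.

To prove \eqref{Zbound}, suppose first that $mn=0$. There are $O(X^2)$ choices of $(m,n,k_3)$. For each of them, the equation $k_1F_1=-k_2F_2$ has $O(X^2)$ solutions in which both sides vanish, and $O(N^{\epsilon}X^2)$ other solutions by the divisor bound.

Now fix $\bx$ with $mn\neq0$, and let $\delta(\bx)=\gcd(F_1,F_2,F_3)$. The solutions $\bk$ form a lattice of rank two and covolume at least $|F_3|/\delta(\bx)$. If $\lambda_1(\bx)$ is the norm of its shortest non-zero vector, the number of its points with $|\bk|\leq X$ is
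\begin{equation}\label{lattice}
\ll1+\frac{X}{\lambda_1(\bx)}+\frac{X^2\delta(\bx)}{|F_3(\bx)|}.
\end{equation}
If $d\mid x^2-y^2$, then $x\equiv\pm y$ modulo some divisor $d'\geq d^{1/2}$ of $d$. So for fixed $m,n$,
$$
\sum_{x_1,x_2}\delta(\bx)\ll\sum_{d\mid F_3}d\,\tau(d)^2\big(Xd^{-1/2}+1\big)^2\ll N^{\epsilon}X^2.
$$
As $|F_3|\geq|mn|$, the first and third terms of \eqref{lattice} contribute $O(N^{\epsilon}X^4)$ in total. The second term contributes
$$
\ll X^{9/2}+\sum_{0<|\bk|\leq X^{1/2}}\frac{X}{|\bk|}\,\#\{|\bx|\leq X:\ \bk\cdot\bF(\bx)=0\}.
$$
The form $\bk\cdot\bF$ is non-zero, so it has $O(X^3)$ zeros. The vectors with $k_1k_2(k_1+k_2)=0$ therefore contribute $O(X^{9/2})$. For the other vectors the equation has the shape $k_1x_1^2+k_2x_2^2=\mathfrak q(m,n)$. The binary form $\mathfrak q$ is non-zero, because its coefficients of $m^2$ and $n^2$ add up to $(k_1+k_2)(a^2+b^2)$. There are $O(X^2)$ solutions with $\mathfrak q(m,n)=0$ and, by (a), $O(N^{\epsilon}X^2)$ others. These vectors contribute $O(N^{\epsilon}X^4)$. This proves \eqref{Zbound}, and with it Proposition \ref{completesums}.

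\end{document}
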